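# Near-linear streaming lower bounds for Max-CUT and all CSPs in the adjacency-list model

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the constraints of a constraint satisfaction problem (CSP) arrive one at a time, the best approximation ratio achievable in sublinear space is the integrality ratio $\alpha_{\mathrm{LP}}$ of its basic linear program. The lower bounds behind this characterization do not cover the adjacency-list model, in which every variable arrives together with all the constraints that contain it. We show that the threshold is the same in this stronger model. For every CSP and every $\epsilon>0$, a $p$-pass adjacency-list algorithm with ratio $\alpha_{\mathrm{LP}}+\epsilon$ needs $n/2^{O(\sqrt{p\log n})}$ bits of space. In particular, beating $1/2$ for Max-CUT needs $n^{1-o(1)}$ space for any $o(\log n)$ passes. The bound persists if every variable arrives with its entire neighborhood of any constant radius. The proof is elementary and uses no Fourier analysis.

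## 1 Introduction

The maximum cut problem (Max-CUT) asks for the largest fraction of the edges of a graph that cross a bipartition of its vertices. It is the simplest example of a constraint satisfaction problem (CSP), where the goal is to satisfy as many local constraints on $n$ variables as possible. A streaming algorithm reads the instance sequentially and estimates this optimum. Random sampling gives a $(1-\epsilon)$-approximation in $\tilde O(n)$ space, so the question is what can be done with substantially less.

In the *edge-arrival* model, where constraints arrive one at a time, this question has been answered. Kapralov, Khanna, and Sudan [KKS15] showed that beating the trivial ratio $1/2$ for Max-CUT in one pass needs about $\sqrt n$ space, and Kapralov and Krachun [KK19] raised this to $\Omega(n)$. Fei, Minzer, and Wang [FMW26a] identified the integrality ratio $\alpha_{\mathrm{LP}}$ of the basic linear program as the multi-pass threshold for every CSP. Singer, Tulsiani, and Velusamy [STV26] and Fei, Minzer, and Wang [FMW26b] proved that exceeding $\alpha_{\mathrm{LP}}$ in one pass needs $\Omega(n)$ space. The latter work gives $n\cdot2^{-O(p)}$ for $p$ passes. On the algorithmic side, Azarmehr, Behnezhad, and Ferrante [ABF26] achieve ratio $\alpha_{\mathrm{LP}}-\epsilon$ in one pass and $n^{1-\Omega_\epsilon(1)}$ space.

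The other standard model for graph streams is the *adjacency-list* model [BKS02, MVV16, KMPV19]. Here every vertex arrives with all of its edges, as it does when a graph is read from an adjacency-list file. An algorithm can compute any function of a full neighborhood, and it sees every edge twice. This provably helps for problems such as triangle counting.

The lower bounds above say nothing about this model, because they give each constraint to a single player of a communication game. With adjacency lists, an edge is known to the owners of both endpoints. To our knowledge, it was open even whether polylogarithmic space suffices to beat $1/2$ for Max-CUT in this model. We determine the threshold for every CSP.

Below, $\mathrm{val}(\Phi)$ is the optimum of an instance $\Phi$ and $\mathrm{lp}(\Phi)$ is the value of its basic LP.

**Theorem 1.1 (Main result).** *Let $\Phi$ be an instance of $\mathrm{CSP}(\mathcal F)$ with $\mathrm{lp}(\Phi)=\gamma$ and $\mathrm{val}(\Phi)=\beta$, and let $0<\epsilon<(\gamma-\beta)/2$. There is a constant $A$ such that the following holds for all $n\ge2$ and $p\ge1$. Every randomized $p$-pass adjacency-list algorithm that distinguishes $n$-variable instances of value at least $\gamma-\epsilon$ from those of value at most $\beta+\epsilon$, with probability at least $2/3$, uses at least*
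$$n\cdot 2^{-A\sqrt{p\log n}}$$
*bits of space. If $\gamma=1$, then "value at least $\gamma-\epsilon$" may be replaced by "value $1$".*

*The bound holds for instances of bounded degree whose variables arrive in the order $1,\dots,n$. For any constant $r$, with $A$ depending on $r$, it also holds if every variable arrives with its radius-$r$ ball in the factor graph.*

**Corollary 1.2.** *For every CSP and every $\epsilon>0$, ratio $\alpha_{\mathrm{LP}}-\epsilon$ is achievable in the adjacency-list model with one pass and $n^{1-\Omega_\epsilon(1)}$ space. Ratio $\alpha_{\mathrm{LP}}+\epsilon$ requires $n^{1-o(1)}$ space, even with $o(\log n)$ passes.*

The algorithm in Corollary 1.2 is that of [ABF26]. The lower bound is new.

**Corollary 1.3.** *For every $\epsilon>0$, distinguishing bipartite graphs from graphs of Max-CUT value at most $1/2+\epsilon$ in $o(\log n)$ passes over an adjacency-list stream requires $n^{1-o(1)}$ space.*

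The range of passes in Corollary 1.3 is optimal: Fei and Rubinfeld [FR26] solve this problem in $O(\log n)$ passes and $O(\sqrt n\log n)$ space. We do not obtain a strictly linear bound, as is known for edge arrivals. Removing the factor $2^{O(\sqrt{\log n})}$ in one pass remains open, as does the case of a random arrival order.

## Related work

**Adjacency-list streams.** Much of the work in this model concerns subgraph counting [BKS02, MVV16, KMPV19]. Kallaugher, McGregor, Price, and Vorotnikova [KMPV19] encountered the sharing of edges between players. Their lower bounds for triangle counting rely on conjectures in number-on-forehead communication. Our bounds are unconditional.

**Hard instances with small components.** Verbin and Yu [VY11] proved streaming lower bounds using disjoint unions of cycles. These were extended to several passes in [AKSY20, AN21]. For Max-CUT, such instances rule out ratios close to $1$. Our instances also have small components, but the components are graphs of high girth that realize the full integrality gap.

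## 2 Technical overview

We describe the proof for Max-CUT. It has three ingredients: a pair of locally identical graphs, a hybrid argument that removes the sharing of edges, and a communication lower bound on a tree.

**The hard instances.** Let $H$ be a small graph of bounded degree and high girth whose Max-CUT value is close to $1/2$. Two disjoint copies of $H$ have value close to $1/2$, while the bipartite double cover of $H$ has value $1$. Both graphs consist of two "sheets" over $H$. They differ only in whether the sheets cross over each edge.

Our instance consists of many copies of one of these two graphs, together with a few *decoys*. Each decoy is a copy of a ball in $H$, and hence a tree. The vertices are named at random. There is one player for each vertex $v$ of $H$, and it holds the adjacency lists of all vertices lying over $v$.

**Removing the sharing.** Every edge is known to two players. We cannot simply make the shared edges public, since they would reveal the planted cut. Instead, we pass from one instance to the other by crossing the sheets over a single edge in a single copy at a time.

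In one such step, we make everything public except a few widely spaced layers of the tree around that edge. No player then sees two different groups of private edges, so we obtain an ordinary number-in-hand game on a tree. The decoys hide the location of the relevant copy. The price is that the hybrid argument has about $n$ steps, so each step must have advantage much smaller than $1/n$.

**The game on the tree.** To detect a crossing, the players must follow the relevant copy from the root of the tree to its boundary. A short message says little about most of the decoys, so a player is unlikely to say much about the relevant copy by chance. Once some player has done so, its neighbors can follow. However, we order the stream so that this knowledge spreads only a constant distance per pass.

A deep tree therefore needs many chance events, and we show that their probabilities multiply. Finally, the players who say little about the relevant copy act as erasure channels. Unless an entire path escapes erasure, a change of variables shows that the transcript carries no information about the crossing.

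## Bibliographic note

Section 4 combines Trevisan's construction by copying variables and sampling constraints [Tre01] with the deletion method of Erdős [Erd59]. Rewriting an LP solution so that its marginals are uniform follows Yoshida [Yos11] and [FMW26a]. Hybrid arguments for streaming Max-CUT go back to [KKS15].

Tracking which players have found a hidden pointer is in the spirit of pointer-chasing bounds [NW93, AN21] and of the exposure arguments in [KK19, FMW26b]. The comparison with erasures is the idea behind information percolation [EKPS00, PW20]. Claim 5.3 is a standard consequence of concentration for random permutations [Mau79]. What we add is the reduction using decoys in Section 6 and the tree bound in Section 5.

## 3 Preliminaries

We write $[m]=\{1,\dots,m\}$ and take $\log$ to base $2$. We write $\mathrm{tvd}$ for total variation distance.

Fix a finite alphabet $\Sigma$ and a family $\mathcal F$ of predicates $\Sigma^k\to\{0,1\}$, where $k\ge2$. An instance $\Phi$ of $\mathrm{CSP}(\mathcal F)$ is a nonempty list of constraints. Each constraint $C$ applies a predicate $f_C\in\mathcal F$ to $k$ distinct variables. The value $\mathrm{val}(\Phi)$ is the largest fraction of constraints satisfied by an assignment.

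The basic LP chooses a distribution $\mu_v$ on $\Sigma$ for each variable and a distribution $\mu_C$ on $\Sigma^k$ for each constraint. The $i$-th marginal of $\mu_C$ must be $\mu_v$, where $v$ is the $i$-th variable of $C$. The optimum $\mathrm{lp}(\Phi)$ is the maximum of the average of $\mathbb E_{\mu_C}[f_C]$ over the constraints. We set $\alpha_{\mathrm{LP}}=\inf \mathrm{val}(\Phi)/\mathrm{lp}(\Phi)$, over instances with $\mathrm{lp}(\Phi)>0$. An algorithm has ratio $\alpha$ if its output lies in $[\alpha\,\mathrm{val}(\Phi),\mathrm{val}(\Phi)]$ with probability at least $2/3$.

The *factor graph* joins each constraint to its $k$ variables. In an adjacency-list stream, each variable arrives with all constraints containing it. This information is determined by its radius-$2$ ball in the factor graph. The algorithm keeps $s\ge1$ bits between arrivals. It has unlimited time and free access to a random string.

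### 3.1 Covers

A *graph over* $H$ is a graph with a map to $V(H)$ that sends edges to edges. The preimage of $v$ is its *fiber*. Isomorphisms of graphs over $H$ are required to preserve fibers. A *naming* numbers the vertices within each fiber.

We use permutation voltages [GT77]. A *voltage* $\tau$ assigns $\tau_{uv}\in S_q$ to every directed edge of $H$, with $\tau_{vu}=\tau_{uv}^{-1}$. The *cover* $H^\tau$ has vertex set $V(H)\times[q]$ and edges joining $(u,a)$ to $(v,\tau_{uv}(a))$. The identity voltage gives $q$ disjoint copies of $H$.

For any $g_v\in S_q$, replacing each $\tau_{uv}$ by $g_v\tau_{uv}g_u^{-1}$ gives an isomorphic cover. Choosing the $g_v$ from a root outward, we can make $\tau$ the identity on any given subtree of $H$. In particular, every cover of a tree is a disjoint union of copies of that tree.

Suppose that $H$ is a factor graph. Consider a graph over $H$ in which each vertex over a constraint $C$ has exactly one neighbor over each variable of $C$. This graph defines a CSP instance, with predicates and variable positions inherited from $H$. We identify the graph with that instance.

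### 3.2 Concentration inequalities

**Theorem 3.1 (Azuma–Hoeffding).** *Let $Z$ be a sum of $m$ martingale differences. Suppose that each of them, conditioned on the past, lies in an interval of length $w$. Then, for all $\lambda,t>0$,*
$$\mathbb E[e^{\lambda Z}]\le e^{\lambda^2mw^2/8}\qquad\text{and}\qquad \Pr[Z\ge t]\le e^{-2t^2/(mw^2)}.$$

## 4 From integrality gaps to instances of high girth

In this section, we turn an integrality gap into two covers of the same high-girth graph.

**Theorem 4.1.** *For every instance $\Phi$ and every $\epsilon\in(0,1)$, there are constants $\Delta$ and $q$ with the following property. For every integer $g\ge1$, there is a factor graph $H$ with maximum degree at most $\Delta$, girth greater than $g$, and $2^{O(g)}$ vertices. It has a voltage $\tau$ with values in $S_q$ such that*
$$\mathrm{val}(H)\le\mathrm{val}(\Phi)+\epsilon\qquad\text{and}\qquad\mathrm{val}(H^\tau)\ge\mathrm{lp}(\Phi)-\epsilon .$$
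*If $\mathrm{lp}(\Phi)=1$, then $H^\tau$ is satisfiable.*

*Proof.* Let $\Phi$ have $n_0$ variables and $m_0$ constraints. Make $t$ copies of each variable and $dt$ copies of each constraint, for parameters $d$ and $t$ chosen below. Each constraint copy picks a uniformly random copy of each of its variables, independently. There are $m_1=dtm_0$ constraints in total.

**The value.** Fix an assignment to the copies. The expected fraction of satisfied constraints equals the expected value of a random assignment to $\Phi$, so it is at most $\mathrm{val}(\Phi)$. By Theorem 3.1 and a union bound, the new instance has value at most $\mathrm{val}(\Phi)+\epsilon/4$, except with probability $|\Sigma|^{n_0t}e^{-\epsilon^2m_1/8}$. Choose the constant $d$ so that this is at most $1/10$ for every $t\ge1$.

**Degrees and short cycles.** Fix a constraint copy and one of its variables. The expected number of other constraints on that variable is at most $dm_0$. Hence the expected fraction of constraints containing a variable of degree greater than $\Delta$ is at most $kdm_0/\Delta$. Choose $\Delta\ge k$ so that this is at most $\epsilon/100$.

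A cycle through $j$ constraints is specified by these constraints and two positions in each of them. It is present with probability at most $t^{-j}$. So the expected number of cycles of length at most $g$ is at most
$$\sum_{j\le g}(k^2m_1/t)^j\le g(k^2dm_0)^g .$$
This is at most $\epsilon m_1/100$ for a suitable $t=2^{O(g)}$.

Delete every constraint containing a variable of degree greater than $\Delta$, and one constraint from each short cycle. By Markov's inequality, there is an outcome in which the value bound holds and at most an $\epsilon/4$ fraction of the constraints is deleted. Let $H$ be the resulting factor graph. The deletion changes any average of numbers in $[0,1]$ over the constraints by at most $\epsilon/4$. Thus $\mathrm{val}(H)\le\mathrm{val}(\Phi)+\epsilon/2$.

**The voltage.** Take a rational optimal LP solution for $\Phi$, with common denominator $q$. For each variable $v$, choose $\lambda_v:[q]\to\Sigma$ with empirical distribution $\mu_v$. For each constraint $C$, choose $y^1,\dots,y^q\in\Sigma^k$ with empirical distribution $\mu_C$.

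Let $v$ be the $i$-th variable of $C$. Since the marginals agree, there is a permutation $\tau_{C,i}$ with $\lambda_v(\tau_{C,i}(a))=y^a_i$ for all $a$. Put this voltage on the edge from each copy of $C$ to its $i$-th variable.

For each copy $v'$ of $v$, assign $\lambda_v(a)$ to $(v',a)$. This satisfies an $\mathbb E_{\mu_C}[f_C]$ fraction of the constraints lying over each copy of $C$. Hence $\mathrm{val}(H^\tau)\ge\mathrm{lp}(\Phi)-\epsilon/4$, and every constraint is satisfied if $\mathrm{lp}(\Phi)=1$. ∎

## 5 A communication lower bound on trees

In this section, we define and analyze the game to which each hybrid step will be reduced.

**Definition 5.1 (The tree game).** Let $\Gamma$ be a finite group, let $m$ be a positive integer, and let $\mathcal T$ be a rooted tree of depth at most $h$. The root and the nodes at depth exactly $h$ are *terminals*. All other nodes are *hidden*. For $c\in\Gamma$, the distribution $P_c$ is generated as follows.

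1. Each node $K$ receives a *key* $(\phi_K,x_K)\in[m]\times\Gamma$. The keys of hidden nodes are independent and uniform. The root has key $(1,c)$, and the nodes at depth $h$ have key $(1,\mathrm{id})$.
2. Each node $K'$ with parent $K$ receives a permutation $\pi_{K'}$ of $[m]$ and a labeling $\sigma_{K'}:[m]\to\Gamma$. Given the keys, these pairs are independent and uniform subject to
$$\pi_{K'}(\phi_K)=\phi_{K'},\qquad \sigma_{K'}(\phi_K)=x_{K'}x_K^{-1}.$$
3. Each node that has children is a *player*. Its input consists of the pairs $(\pi_{K'},\sigma_{K'})$ of its children. The keys are not given to the players.

A protocol follows a fixed schedule of turns. At each turn, one player writes $s$ bits on a shared blackboard. The protocol has $R$ *phases* if its turns split into $R$ consecutive blocks such that a parent and its child never both speak in one block.

**Theorem 5.2.** *Let $R,J\ge1$ be integers and let $h\ge3RJ$. Suppose that every node of $\mathcal T$ has at most $b$ children. Consider a deterministic protocol with $R$ phases and $T$ turns. Suppose that*
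$$\Lambda\ge\max\{|\mathcal T|,\ T,\ J,\ \ln(m|\Gamma|),\ 384(b+1)^2|\Gamma|^{2b}\}\qquad\text{and}\qquad m\ge\Lambda^9s .$$
*Then, for all $c,c'\in\Gamma$, the transcripts under $P_c$ and $P_{c'}$ have total variation distance at most $2\Lambda^{1-J}$.*

*Proof.* Set
$$\theta=\frac1{2\Lambda},\qquad d=\Lambda s+2\Lambda\ln(m|\Gamma|)\le3\Lambda^2s .$$
Let $Q$ be the distribution in which all pairs $(\pi,\sigma)$ are independent and uniform. Let $\nu_c$ be the law of the collection $\xi$ of keys.

**Likelihood ratios.** Consider a player $K$ with children $K_1,\dots,K_j$. *Row* $i$ of its input is the tuple $(\pi_{K_l}(i),\sigma_{K_l}(i))_{l\le j}$. We identify a triple $\omega=(i,\mathbf j,\mathbf g)\in[m]\times[m]^j\times\Gamma^j$ with the event that row $i$ equals $(\mathbf j,\mathbf g)$. Then $Q(\omega)=(m|\Gamma|)^{-j}$. The keys determine the *planted row*
$$\omega_K=\big(\phi_K,\ (\phi_{K_l})_l,\ (x_{K_l}x_K^{-1})_l\big).$$

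The inputs that produce a given transcript prefix $z$ form a product set $\prod_K\mathcal A_K(z)$. For $Q(z)>0$, define
$$\ell_K(z,\omega)=\frac{Q(\mathcal A_K(z)\mid\omega)}{Q(\mathcal A_K(z))}=\frac{Q(\omega\mid z)}{Q(\omega)} .$$
For fixed $\omega$, this is a nonnegative martingale under $Q$. It starts at $1$, changes only at the turns of $K$, and is at most $(m|\Gamma|)^j$. The players' inputs are independent given the keys, so
$$P_c(z,\xi)=Q(z)\,\nu_c(\xi)\prod_K\ell_K(z,\omega_K).\tag{1}$$

Call $z$ *typical* if $Q(z)\ge e^{-d}$. Every prefix of a typical transcript is typical. There are at most $2^{\Lambda s}$ full transcripts, and the product in (1) is at most $(m|\Gamma|)^\Lambda$. Therefore
$$P_c[\text{the full transcript is atypical}]\le2^{\Lambda s}e^{-d}(m|\Gamma|)^\Lambda\le m^{-\Lambda}\le\theta^J.\tag{2}$$

**Claim 5.3.** *If $z$ is typical and $\omega$ is uniform, then $\mathbb E_\omega|\ell_K(z,\omega)-1|\le(b+1)\sqrt{2d/m}$.*

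*Proof.* Put $\mathcal A=\mathcal A_K(z)$, so that $Q(\mathcal A)\ge e^{-d}$. For each $i$, choose an event $E_i$, depending only on row $i$, that maximizes $Q(E_i\mid\mathcal A)-Q(E_i)$. Let $Z=\sum_i(\mathbf 1_{E_i}-Q(E_i))$. By the definition of total variation distance, the quantity to be bounded equals $(2/m)\,\mathbb E_Q[Z\mid\mathcal A]$.

Reveal the rows in order. Given the earlier rows, the completions for two values of the next row can be coupled using at most one transposition in each permutation. They then differ in at most $b+1$ rows. So Theorem 3.1 applies to the Doob martingale of $Z$ with $w=b+1$. By Jensen's inequality,
$$\lambda\,\mathbb E_Q[Z\mid\mathcal A]\le\ln\mathbb E_Q[e^{\lambda Z}\mid\mathcal A]\le d+\lambda^2m(b+1)^2/8 .$$
Optimizing $\lambda$ gives $\mathbb E_Q[Z\mid\mathcal A]\le(b+1)\sqrt{dm/2}$. ∎

**Exposing players.** Say that $z$ *hits* $K$ if
$$\max_{\mathbf g}\big|\ell_K\big(z,(\phi_K,(\phi_{K_l})_l,\mathbf g)\big)-1\big|>\theta .$$
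Call the root and the players at depth $h-1$ *border players*.

If $K$ is not a border player, then $K$ and all its children are hidden, so $\omega_K$ is uniform. Fix a typical $z$ and take the expectation over the keys of $K$ and its children. We bound the maximum over $\mathbf g$ by a sum and apply Markov's inequality and Claim 5.3:
$$
\begin{aligned}
\mathbb E\big[\ell_K(z,\omega_K)\mathbf 1[z\text{ hits }K]\big]
&\le\mathbb E|\ell_K(z,\omega_K)-1|+\Pr[z\text{ hits }K]\\
&\le\Big(1+\frac{|\Gamma|^b}{\theta}\Big)(b+1)\sqrt{2d/m}\\
&\le4\sqrt6\,(b+1)|\Gamma|^b\Lambda^{-5/2}\ \le\ \theta/\Lambda .
\end{aligned}\tag{3}
$$

We now go through the turns and mark some players as *exposed*. Suppose that the speaker $K$ at turn $t$ is not yet exposed.

- If $K$ is a border player, or its parent or one of its children is exposed, then we expose $K$. We call this turn *forced*.
- Otherwise, we expose $K$ if $z_{\le t}$ hits it. We then call this turn *spontaneous*.

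A player that is still unexposed has never been hit.

**Claim 5.4.** *Under $P_c$, the probability that the transcript is typical and has at least $J$ spontaneous turns is at most $2\theta^J$.*

*Proof.* Fix a set $S$ of $J$ turns, and let $t^*=\max S$. Let $\mathcal E_S$ be the event that $z_{\le t^*}$ is typical and that the first $J$ spontaneous turns are exactly those in $S$. We may assume that $\mathcal E_S$ is nonempty. On this event, for each $t\le t^*$, the set $X_t$ of players exposed by turn $t$ is determined by $S$ and the schedule alone.

For a player $K\in X_{t^*}$ exposed at turn $u$, define an indicator $I_K$ as follows.

- If $u\notin S$, then $I_K$ indicates that $\ell_K(z_{<u},\omega_K)\le1+\theta$.
- If $u\in S$, then $I_K$ indicates that $z_{\le u}$ is typical and hits $K$.

Put
$$Z_t=\prod_{K\in X_t}I_K\,\ell_K(z_{\le t},\omega_K),\qquad Z_0=1 .$$
On $\mathcal E_S$, all the indicators equal $1$, and each player outside $X_{t^*}$ has likelihood ratio at most $1+\theta$. By (1),
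$$P_c(\mathcal E_S)\le(1+\theta)^{\#\{\text{players outside }X_{t^*}\}}\ \mathbb E[Z_{t^*}],$$
where the expectation is over *independent* $z\sim Q$ and $\xi\sim\nu_c$. We compare $Z_t$ with $Z_{t-1}$ according to the speaker $K$ at turn $t$.

1. If $K\notin X_t$, then $Z_t=Z_{t-1}$.
2. If $K\in X_{t-1}$, the martingale property gives $\mathbb E[Z_t]=\mathbb E[Z_{t-1}]$.
3. If the turn is forced, the martingale property gives
$$\mathbb E[Z_t\mid z_{<t},\xi]=Z_{t-1}\,I_K\,\ell_K(z_{<t},\omega_K)\le(1+\theta)Z_{t-1}.$$
4. If $t\in S$, then $K$ is not a border player, and none of $K$, its parent, and its children lies in $X_{t-1}$. Hence $Z_{t-1}$ does not depend on the keys of $K$ and its children. Averaging over these keys and using (3) gives $\mathbb E[Z_t]\le(\theta/\Lambda)\,\mathbb E[Z_{t-1}]$.

Each player contributes the factor $1+\theta$ at most once. So
$$P_c(\mathcal E_S)\le(1+\theta)^\Lambda(\theta/\Lambda)^J\le2(\theta/\Lambda)^J.$$
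There are at most $\Lambda^J$ choices of $S$. ∎

**Claim 5.5.** *If there are fewer than $J$ spontaneous turns, then every node at depth $h$ has at least $J$ ancestors that are players and are never exposed.*

*Proof.* Trace the forced exposures backward. Every exposed player ends a chain of adjacent players that were exposed at increasing times. The chain starts at a border player or at a spontaneously exposed player.

Players are exposed at their own turns, and adjacent players speak in different phases. The chain therefore has at most $R$ members. So every exposed player is within distance $R-1$ of a border player or of a spontaneously exposed player.

Consider the $h$ proper ancestors of a node at depth $h$. At most $2R$ of them are within distance $R-1$ of a border player. Each spontaneous exposure accounts for at most $2R-1$ more. At most $2RJ$ of these ancestors are thus exposed, and $h-2RJ\ge J$. ∎

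**Erasures.** For a full transcript $z$, let
$$\kappa_K=\min_{\mathbf g}\ell_K\big(z,(\phi_K,(\phi_{K_l})_l,\mathbf g)\big).$$
This depends on $z$ and $\phi$, but not on $x$. Given $(z,\xi)\sim P_c$, declare each player *open* independently with probability $1-\kappa_K/\ell_K(z,\omega_K)$. Let $O$ be the set of open players. By (1),
$$P_c(z,\phi,O)=Q(z)\Pr[\phi]\ \prod_{K\notin O}\kappa_K\ \cdot\ \mathbb E_x\prod_{K\in O}\big(\ell_K(z,\omega_K)-\kappa_K\big),\tag{4}$$
where the products range over players. Only the expectation over $x$ can depend on $c$.

Let $\mathcal C$ be the set of nodes all of whose proper ancestors are open. It contains the root. Say that $O$ *percolates* if $\mathcal C$ contains a node at depth $h$.

Suppose that $O$ does not percolate. Replace $x_K$ by $x_Kc^{-1}c'$ for every $K\in\mathcal C$. Since the root is the only terminal in $\mathcal C$, this maps $\nu_c$ to $\nu_{c'}$. An open player lies in $\mathcal C$ exactly when its children do. Hence the substitution preserves $x_{K'}x_K^{-1}$ for every open $K$ and each of its children $K'$. It follows that (4) has the same value for $c$ and $c'$.

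The distance between the two transcript distributions is therefore at most $P_c[O\text{ percolates}]$.

A player that is never exposed has $\kappa_K\ge1-\theta$ and $\ell_K(z,\omega_K)\le1+\theta$. It is open with probability at most $2\theta$. Now combine (2), Claims 5.4 and 5.5, and a union bound over the nodes at depth $h$:
$$P_c[O\text{ percolates}]\le\theta^J+2\theta^J+\Lambda(2\theta)^J\le2\Lambda^{1-J}.\qquad∎$$

## 6 Lower bound for adjacency-list streams

In this section, we first show that any two covers of a high-girth graph are indistinguishable once decoys are added. We then apply this to the covers from Section 4.

Fix integers $\Delta\ge2$ and $q,r\ge1$, and define the constants
$$L=2r+2,\qquad\chi=\Delta^{4L+1},\qquad b=\Delta^L,\qquad\Lambda_0=384(b+1)^2(q!)^{2b}.$$
Given integers $p,J\ge1$, put
$$R=p\chi,\qquad h=3RJ,\qquad D=hL.$$

Let $H$ be a bipartite graph with sides $U$ and $W$, maximum degree at most $\Delta$, and girth greater than $4D$. Greedily color $H$ with $\chi$ colors so that distinct vertices within distance $4L$ get different colors. Order the vertices by color, breaking ties arbitrarily.

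A *$(p,s)$-protocol* receives a named graph over $H$. It has one party for each $v\in V(H)$. Party $v$ sees all edges lying over those edges of $H$ whose endpoints are both within distance $r$ of $v$. In particular, it knows the radius-$r$ ball around every vertex in its fiber. In each of $p$ rounds, the parties write $s$ bits on a blackboard in the above order. Public randomness is allowed.

For $u\in U$, the ball $B(u,D)$ in $H$ is a tree. Let $F_u$ consist of $(m-1)q$ disjoint copies of this ball, viewed as a graph over $H$. The *decoy forest* is $F=\bigsqcup_{u\in U}F_u$.

**Theorem 6.1.** *Suppose that $\Lambda\ge\max\{\Lambda_0,\ p|V(H)|,\ J,\ \ln(m\,q!)\}$ and $m\ge\Lambda^9s$. Let $\tau,\tau'$ be voltages with values in $S_q$, and let $M\ge1$. Run a $(p,s)$-protocol on uniformly random namings of*
$$M\cdot H^\tau\sqcup F\qquad\text{and}\qquad M\cdot H^{\tau'}\sqcup F,$$
*where $M\cdot X$ denotes $M$ disjoint copies of $X$. The two transcripts, together with the public randomness, have total variation distance at most $2M|E(H)|\,\Lambda^{1-J}$.*

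*Proof.* We pass from the first graph to the second by changing the voltage of one edge in one copy at a time. This takes at most $M|E(H)|$ steps. It suffices to bound the distance in each step by $2\Lambda^{1-J}$.

Consider a step that changes the edge $u_0w_0$, where $u_0\in U$. The two graphs have the form
$$H^\rho\sqcup F_{u_0}\sqcup Z\qquad\text{and}\qquad H^{\rho'}\sqcup F_{u_0}\sqcup Z,$$
where $Z$ is a fixed graph over $H$, and $\rho,\rho'$ differ only on $u_0w_0$. Let $B=B(u_0,D)$. By Section 3.1, we may assume that $\rho$ is the identity on $B$. Write $\rho'_{u_0w_0}=g$.

**The tree.** Root $B$ at $u_0$, and consider the branch consisting of $u_0$, $w_0$, and the descendants of $w_0$. Call an edge of this branch *private* if it joins depth $iL$ to depth $iL+1$ for some $0\le i<h$.

Deleting the private edges splits the branch into *clusters*. One cluster is $\{u_0\}$. Each of the others is a subtree lying in depths $iL+1,\dots,(i+1)L$ for some $i$. Contracting the clusters gives a tree $\mathcal T$ of depth at most $h$, rooted at $\{u_0\}$. Each node of $\mathcal T$ has at most $b$ children.

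We play the tree game on $\mathcal T$ with $\Gamma=S_q$. A private edge *belongs to* the cluster containing its upper endpoint. Note that all edges of $H$ that meet a hidden cluster lie in $B$.

**Building the graph.** From an input to the tree game, we build a graph $Y$ over $H$. The fiber of $v$ is $[m]\times[q]$ if $v\in B$, and $\{1\}\times[q]$ otherwise. The edges are as follows, for all $i\in[m]$ and $a\in[q]$.

1. Over a private edge from $u$ down to a vertex $v$ in cluster $K'$, join $(u,i,a)$ to $\big(v,\pi_{K'}(i),\sigma_{K'}(i)(a)\big)$.
2. Over any other edge $uv$ of $B$, join $(u,i,a)$ to $(v,i,a)$.
3. Over an edge $uv$ not in $B$, join $(u,1,a)$ to $(v,1,\rho_{uv}(a))$.

**Claim 6.2.** *Under $P_{\mathrm{id}}$, the graph $Y$ is always isomorphic to $H^\rho\sqcup F_{u_0}$. Under $P_{g^{-1}}$, it is always isomorphic to $H^{\rho'}\sqcup F_{u_0}$.*

*Proof.* If $v$ lies in a hidden cluster, let $(\phi_v,x_v)$ be the key of that cluster. For every other vertex, including $u_0$, put $(\phi_v,x_v)=(1,\mathrm{id})$.

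No edge of $Y$ leaves the set of vertices of the form $(v,\phi_v,a)$. On this set, identify $(v,\phi_v,x_v(a))$ with $(v,a)$. Under $P_c$, this gives a cover of $H$ whose voltage is $c^{-1}$ on $u_0w_0$, the identity on the rest of $B$, and $\rho$ outside $B$.

The remaining vertices form a cover of the tree $B$ with $(m-1)q$ sheets. This cover is isomorphic to $F_{u_0}$. ∎

**Claim 6.3.** *The private edges seen by any one party all belong to the same cluster. If two parties see private edges belonging to a cluster and to one of its children, respectively, then these parties have different colors.*

*Proof.* Consider private edges that belong to different clusters. If they lie in different layers, the depths of their endpoints differ by at least $L-1$. If they lie in the same layer, the path between them in $B$ leaves both clusters through their top vertices, and has length at least $2L$.

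In both cases their endpoints are at distance at least $2r+1$ in $B$. A path of length at most $2r$ between them in $H$ would create a cycle of length at most $2D+2r\le4D$, which is impossible. So no party sees both edges.

For the second statement, the two parties are distinct by the first statement. Each cluster has height at most $L-1$. The distance between the parties is therefore at most
$$r+2(L-1)+1+(L-1)+r\le4L,$$
and their colors differ. ∎

**The simulation.** The players of the tree game add $Z$ to $Y$. They then use public randomness to name each fiber uniformly at random. By Claim 6.2, the result has exactly the distribution of the corresponding hybrid.

By Claim 6.3, a party that sees a private edge can be simulated by a single player. The message of any other party is determined by the earlier messages and the public randomness, so every player can compute it.

The simulation has at most $p|V(H)|$ turns. Group the turns by round and color. By Claim 6.3, this gives $R=p\chi$ phases. For each value of the public randomness, Theorem 5.2 bounds the distance between the transcripts by $2\Lambda^{1-J}$. Averaging completes the proof. ∎

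We can now prove the results stated in the introduction.

*Proof of Theorem 1.1.* Take $r\ge2$, which includes the adjacency-list model. Put $w=\sqrt{p\log n}$. We may assume that $p\le\log n$, since otherwise the claimed bound is below $1$ for $A\ge1$. Set
$$J=\Big\lceil\sqrt{(\log n)/p}\Big\rceil+2 .$$
Then $pJ\le w+3p\le4w$.

Take $\Delta$ and $q$ from Theorem 4.1 with error $\epsilon/2$. With the notation of this section, $D=O(w)$. Apply that theorem with girth parameter $4D$ to obtain $H$ and $\tau$, and let $U$ be the set of variables of $H$. Then $|V(H)|=2^{O(w)}$.

Since $p\le w$ and $\log n\le w^2$, there is a constant $A_1\ge1$ such that $\Lambda=2^{\lceil A_1w\rceil}$ satisfies
$$\Lambda\ge\max\{\Lambda_0,\ p|V(H)|,\ J,\ \ln(n\,q!),\ 10\Delta,\ 8q/\epsilon\}.$$
Suppose that an algorithm with $s\le n/\Lambda^{13}$ bits exists. Put
$$m=\Lambda^9s,\qquad M=\big\lceil2m|V(H)|^2/\epsilon\big\rceil,$$
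and consider
$$X_{\mathrm{yes}}=M\cdot H^\tau\sqcup F,\qquad X_{\mathrm{no}}=M\cdot H^{\mathrm{id}}\sqcup F .$$

**The instances.** Each decoy is a ball of even radius around a variable. All of its constraints therefore have their $k$ variables, and both graphs are CSP instances of degree at most $\Delta$.

The forest $F$ has at most $qm|V(H)|^2\le\epsilon qM/2$ vertices. So each graph has at most
$$2qM|V(H)|\le(8q/\epsilon)\,m|V(H)|^3\le\Lambda^{13}s\le n$$
vertices. We add isolated variables to reach exactly $n$ variables.

The covers contain at least $qM$ constraints, so the decoys contain at most an $\epsilon/2$ fraction of all constraints. By Theorem 4.1,
$$\mathrm{val}(X_{\mathrm{yes}})\ge\gamma-\epsilon,\qquad\mathrm{val}(X_{\mathrm{no}})\le\beta+\epsilon .$$
Every decoy is isomorphic to a subinstance of $H^\tau$, because a cover of a tree is a union of copies of that tree. Hence $X_{\mathrm{yes}}$ is satisfiable when $\gamma=1$.

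**The stream.** Name each fiber uniformly at random. Number the variables fiber by fiber, in the chosen order of $V(H)$, and put the added isolated variables last. Present them in the order $1,\dots,n$.

The algorithm now gives a $(p,s)$-protocol. Each party in $U$ runs it on the variables in its fiber and writes down the memory state. The parties in $W$ write zeros. The isolated variables require no input to process, and the algorithm's random string is public.

We have $M|E(H)|\le\Delta M|U|\le\Delta n$ and
$$\Lambda^{J-1}\ge10\Delta\cdot2^{\,w\sqrt{(\log n)/p}}=10\Delta n .$$
By Theorem 6.1, the outputs on the two instances have total variation distance at most $1/5$. Correctness requires distance at least $1/3$, a contradiction. Hence $s>n/\Lambda^{13}\ge n\,2^{-26A_1w}$. ∎

*Proof of Corollary 1.2.* For the upper bound, run the algorithm of [ABF26], feeding it each constraint when the constraint's first variable arrives.

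For the lower bound, we may assume that $\alpha_{\mathrm{LP}}+\epsilon\le1$. Choose $\Phi$ with $\beta/\gamma<\alpha_{\mathrm{LP}}+\epsilon$. For a sufficiently small $\epsilon'>0$, we have $\beta+\epsilon'<(\alpha_{\mathrm{LP}}+\epsilon)(\gamma-\epsilon')$. An algorithm with ratio $\alpha_{\mathrm{LP}}+\epsilon$ then solves the gap problem of Theorem 1.1 with error $\epsilon'$. ∎

*Proof of Corollary 1.3.* Let $\Phi$ be the complete graph on $t$ vertices, for a large even $t$. Its Max-CUT value is $t/(2(t-1))$. Its LP value is $1$, by taking each $\mu_C$ uniform on $\{01,10\}$. Now apply Theorem 1.1. ∎
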